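# Length scale competition for sine-Gordon kinks: An exact collective coordinate approach

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a deceleration law for sine-Gordon kinks in a periodic medium of small amplitude $\epsilon$ and wavenumber $k$. The law holds for the full field equation on times of order $\epsilon^{-2}$, away from at most six explicit velocities. Kinks slower than $(1+k^2)^{-1/2}$ keep their velocity. Faster kinks, launched with an outgoing tail of vanishing energy, lose an amount of velocity that is independent of $\epsilon$. Without the tail, the same law is proved up to times $\epsilon^{-8/5}$. The loss rate is explicit and decays exponentially in the ratio of kink width to wavelength. The position–width reduction misses this loss entirely.

**Keywords:** Kinks, periodic media, length scale competition, Bäcklund transformation, radiative friction

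**LEAD PARAGRAPH**

**A kink crosses a very coarse or a very fine periodic medium almost undisturbed, but it is slowed when the period is close to its own size. This effect has been described with truncated models and with formal expansions. Here we use collective coordinates that discard nothing and bound the radiation that accompanies them. The outcome is a single equation for the velocity, with an error estimate that remains valid after the kink has radiated a finite part of its energy.**

## I. INTRODUCTION

Solitons usually respond to weak perturbations as particles do. Length scale competition, found for breathers in [1] and for kinks in [2], is the failure of this picture when the perturbation varies on the scale of the soliton. Its basic model is

$$\phi_{tt}-\phi_{xx}+(1+\epsilon\cos kx)\sin\phi=0. \tag{1}$$

Cuenda and Sánchez [3] reduced (1) to equations for the kink position and width. Integrating them numerically at $\epsilon=0.7$, they found trapping at intermediate $k$. Such reductions have since been refined for related media [4], with their accuracy assessed by simulation.

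A second approach is first-order perturbation theory around a uniformly moving kink. It predicts emission above $v_c=(1+k^2)^{-1/2}$ and gives the emitted power [5,6]. The threshold was questioned in [2], because simulations did not show it and because the true velocity is never uniform.

Rigorous work on perturbed kinks [7] justifies particle dynamics while the radiation has small energy. The same is true of the recent analysis of gray solitons and their radiation in [8]. Radiation damping has been proved for bound states and for tracer particles in three dimensions [9]. We know of no proof that a kink in a periodic medium slows down.

This paper gives such a proof. The difficulty is that the radiation acquires energy of order one, interacts with itself and with the medium, and acts back on the kink that sets its phase. We remove the kink by a Bäcklund transformation, as is done for the unperturbed equation in [10], and use the standard treatment of cubic wave packets and normal forms [11]. The main new step is to build the emitted wave on a causal average of the *actual* trajectory, which lets us close the feedback loop. Section II contains the theorem and its proof, and Sec. III compares it with [2,3].

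## II. EXACT COLLECTIVE COORDINATE APPROACH

### A. The deceleration law

For a rapidity $\theta>0$ write $\gamma=\cosh\theta$, $\sigma=\sinh\theta$ and $v=\tanh\theta$. Set $\mathcal P(\theta)=0$ for $v<v_c$. For $v>v_c$ set

$$\mathcal P=\frac{\pi^2k^2}{8\gamma\sigma\beta}\sum_\pm b_\pm\operatorname{sech}^2\frac{\pi b_\pm}{2},\qquad \beta=\sqrt{k^2\sigma^2-1},\quad b_\pm=k\gamma\pm\beta. \tag{2}$$

Then $\epsilon^2\mathcal P$ is the first-order power studied in [5,6], which we recompute below. Let $\vartheta(\tau)$ solve

$$\frac{d\vartheta}{d\tau}=-\Gamma(\vartheta),\qquad \Gamma=\frac{\mathcal P}{8\sigma},\qquad \vartheta(0)=\theta_0. \tag{3}$$

The *exceptional velocities* are

$$\frac1{\sqrt{1+k^2}},\quad \frac1{\sqrt{1+4k^2}},\quad \frac k{\sqrt{k^2+4}},\quad \frac{\sqrt{k^2+4}}{3k},\quad \frac{\sqrt{k^2+4}}{5k},\quad \frac{\sqrt{k^2+1}}{2k}. \tag{4}$$

**Theorem.** *Fix $k>0$, $v_0=\tanh\theta_0\in(0,1)$, and any $\tau_1>0$ such that $\tanh\vartheta$ avoids (4) on $[0,\tau_1]$. For small $\epsilon>0$, in each case below there is a $C^1$ function $X(t)$ such that the solution of (1) satisfies*

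$$|\dot X-\tanh\vartheta(\epsilon^2t)|+\sup_x\left|\phi-4\arctan e^{(x-X)\cosh\vartheta(\epsilon^2t)}\right|\le C\delta,\qquad 0\le t\le T,$$

*with $C$ independent of $\epsilon$.*

*(a) $v_0<v_c$, the data are those of the unperturbed kink at $x=0$ with velocity $v_0$, $T=\tau_1\epsilon^{-2}$ and $\delta=\epsilon^{4/5}$.*

*(b) $v_0>v_c$, the data are those of the unperturbed kink, $T=\epsilon^{-8/5}$ and $\delta=\epsilon^{3/5}$.*

*(c) $v_0>v_c$, the kink carries the explicit outgoing tail of Sec. II E, $T=\tau_1\epsilon^{-2}$ and $\delta=\epsilon^{4/5}$. The tail changes $\phi(\cdot,0)$ by $O(\epsilon)$ uniformly, and the data by $O(\epsilon^{1/5})$ in $H^1\times L^2$.*

The velocity loss is of order $\epsilon^{2/5}\gg\delta$ in (b), and of order one in (c).

**Conventions.** Put $L=\epsilon^{-4/5}$ in case (b) and $L=\epsilon^{-8/5}$ otherwise. In all cases

$$T(\epsilon L^{-3/2}+\epsilon^2L^{-1/2}+\epsilon^3)\le C\delta,\qquad \epsilon^{1/2}T\delta^2\le C\epsilon^{1/10}. \tag{5}$$

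Rapidities range over a compact neighborhood of $\vartheta([0,\tau_1])$ that avoids (4). We write $y=x-X$, $\zeta=kX$, $\langle y\rangle=\sqrt{1+y^2}$, and

$$\langle f,g\rangle=\operatorname{Re}\int fg^*dx,\qquad \|f\|^2=\langle f,f\rangle,\qquad |f|_\pm=\|\langle y\rangle^{\pm10}f\|.$$

Functions of the wavenumber $\xi$, such as $\omega=\sqrt{1+\xi^2}$, act as Fourier multipliers, with $\hat f=\int e^{-i\xi y}f\,dy$. Fix a smooth $\chi$ equal to 0 on $(-\infty,1]$ and to 1 on $[2,\infty)$, and let $\chi_\pm(y)=\chi(\pm y)$.

A real-linear operator is *local* if it is bounded from $|\cdot|_-$ to $|\cdot|_+$. Smooth multipliers of order zero preserve both weighted spaces. Commutators of $\chi_\pm$ with smooth multipliers of order at most one are local.

A *profile* $H(y,\zeta,\theta)$ is Schwartz in $y$, smooth in $\theta$, and a trigonometric polynomial of degree at most two in $\zeta$.

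### B. The coordinates

Let $K=4\arctan e^{\gamma y}$, $s=\operatorname{sech}\gamma y$ and $c=-\tanh\gamma y$. Our variables are $X$, $\theta$ and $w=\omega u+ip\in L^2$, with $u,p$ real. They define the field through

$$\phi_x=p+\mathcal A,\qquad \phi_t=u_x+\mathcal B,\qquad \int(\phi-K)s\,dx=0, \tag{6}$$

$$\mathcal A=e^{-\theta}\sin\tfrac{\phi+u}2+e^{\theta}\sin\tfrac{\phi-u}2,\qquad \mathcal B=e^{-\theta}\sin\tfrac{\phi+u}2-e^{\theta}\sin\tfrac{\phi-u}2 .$$

The choice $w=0$ gives the unperturbed kink. We do not require $\|w\|$ to be small, only the local size

$$m(x)=\int e^{-|x-x'|/8}\,(|u|+|u_x|+|p|)(x')\,dx'.$$

Define unimodular multipliers $M_\pm$ and an operator $\mathcal L$ by

$$M_\pm=\frac{\pm\sigma-i\omega}{\pm\gamma+i\xi},\qquad \mathcal L=\sum_\pm\chi_\pm\mathcal L_\pm,$$

$$\mathcal L_\pm w=-M_\pm^{-1}\left[i\epsilon\cos(kx)\,\omega^{-1}\operatorname{Re}(M_\pm w)+\dot\theta\,(\partial_\theta M_\pm)w\right].$$

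**Lemma 1.** *While $\sup m$ is small, (6) determines $\phi$ with $|\phi-K|\le Cm$, and (1) is solved by a locally well-posed system of the form*

$$\dot X=v+\langle w,H_X\rangle+O(\epsilon|w|_-+|w|_-^2),\qquad \dot\theta=\epsilon f_1(\zeta,\theta)+O(\epsilon|w|_-), \tag{7}$$

$$w_t+i\omega w=i(u-\sin u)+\epsilon G+\mathcal Lw+\epsilon\mathcal Kw+\epsilon N. \tag{8}$$

*The profile $H_X$ is independent of $\zeta$. The function $f_1$, the profile $G$ and the local operator $\mathcal K$ contain only the harmonics $e^{\pm i\zeta}$. The remainder satisfies $\|N\|\le C(|w|_-^2+\|m^3\|)$, and $\langle N,H\rangle=O(|w|_-^2)$ for every profile $H$. Finally, there is a profile $V_1$ such that*

$$\mathcal E=8\gamma+\epsilon V_0+\epsilon\langle w,V_1\rangle,\qquad V_0=\frac{2\pi k\cos\zeta}{\gamma^2\sinh(\pi k/2\gamma)},$$

*obeys*

$$\dot{\mathcal E}=-\epsilon\langle w,G\rangle+O(\epsilon^2|w|_-+\epsilon|w|_-^2). \tag{9}$$

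*Proof.* The difference $\eta=\phi-K$ must solve

$$(\partial_x-\gamma c)\eta=p-\sigma cu+O\big(s(\eta^2+u^2)+|\eta|^3+|u|^3\big).$$

Since $s_x=\gamma cs$, the operator on the left is inverted by quadrature. With the normalization $\int\eta s=0$, the inverse has kernel $O(e^{-\gamma|x-x'|})$. We also have $|u|\le Cm$ and $m(x')\le e^{|x-x'|/8}m(x)$. A contraction in the norm $\sup|\eta|/m$ therefore gives $\eta$. It equals its linear part up to $O(\tilde m)$, where $\tilde m=e^{-|y|/2}m^2+m^3$.

Let $A=\mathcal A_\phi=\mathcal B_u$, $B=\mathcal A_u=\mathcal B_\phi$ and $f=-\epsilon\cos kx\sin\phi$. Evolve by

$$u_t=p+g,\qquad p_t=u_{xx}-\sin u+h,$$

where

$$g_x+Ag-\dot\theta\mathcal A=f,\qquad h=\dot\theta\mathcal B-Bg, \tag{10}$$

$$\int\left[(u_x+\mathcal B)s+(\phi-\pi)(\dot\theta\,\partial_\theta s-\dot Xs_x)\right]dx=0. \tag{11}$$

At $w=0$ the first equation in (10) reads $(sg)_x=sf+2\gamma s^2\dot\theta$. Its only bounded solution has $\dot\theta=-\frac14\int sf$, and $g$ is again given by a kernel $O(e^{-\gamma|x-x'|})$. For small $m$, a Neumann series in $L^\infty\times\mathbb R$ solves (10). The coefficient of $\dot X$ in (11) is close to 4. By the implicit function theorem, $(g,h,\dot\theta,\dot X)\in H^1\times L^2\times\mathbb R^2$ depends smoothly on the state, so the system is locally well posed.

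To see that it solves (1), use the identities

$$A\mathcal B-B\mathcal A=\sin u,\qquad A\mathcal A-B\mathcal B=\sin\phi .$$

The first shows that $\Delta=\partial_t\phi-u_x-\mathcal B$ satisfies $\Delta_x=A\Delta$. Equation (11) gives $\int\Delta s=0$, so $\Delta=0$. The second then yields $\phi_{tt}-\phi_{xx}+\sin\phi=g_x+Ag-\dot\theta\mathcal A=f$. This computation for smooth data extends by density.

Now expand in $w$. At $(\phi,u)=(K,0)$ all second derivatives of $\mathcal A$, $\mathcal B$ and $\sin\phi$ are $O(s)$. Substitute twice in (10), leaving $\dot\theta$ unexpanded wherever it multiplies a nondecaying term. This expresses $g$, $g_x$ and $h$ as terms of degree zero and one, plus $O(\epsilon\tilde m)$. Together with $m(X)\le C|w|_-$, it gives the bounds on $N$. Equation (7) follows, since $\int(K-\pi)\partial_\theta s=0$ by parity.

Modulo local operators, the linear terms on each side of the kink are found by setting $s=0$ and $c=\mp1$. There (6) linearizes to $\omega\eta+i\phi_t=M_\pm w$, and (10) becomes

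$$if=M_\pm(\omega g+ih)+\dot\theta(\partial_\theta M_\pm)w.$$

This identifies $\mathcal L$. The operator $\mathcal K$ is built from the two quadratures, smooth coefficients and multipliers. It therefore also maps smooth functions with bounded derivatives to Schwartz functions.

For (9), observe from (6) that the unperturbed energy densities of $(\phi,\phi_t)$ and $(u,p)$ differ by $-4A_x$, whose integral is $8\gamma$. Let $V_0+\langle w,V_1\rangle$ be the affine part of $\int\cos kx\,(1-\cos\phi)\,dx$. The conserved energy is then

$$\mathcal E+\tfrac12\|w\|^2+O(\epsilon\|w\|^2+\|w\|^4).$$

The expansions above give

$$\dot{\mathcal E}=\epsilon a_0+\epsilon^2a_1+\epsilon\langle w,H\rangle+O(\epsilon^2|w|_-+\epsilon|w|_-^2),$$

with $a_0,a_1,H$ independent of $\epsilon$ and $w$. Energy conservation holds at every state. Comparing its Taylor coefficients at $w=0$ gives $a_0=a_1=0$ and $H=-G$. ∎

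### C. The wave emitted at constant velocity

In uniform motion, $\partial_t+i\omega$ acts on profiles as

$$\mathcal D=v(k\partial_\zeta-\partial_y)+i\omega .$$

On the harmonic $e^{-in\zeta}$ its symbol is $i[\omega(\xi)-v(\xi+nk)]$, which has no zeros for $n\le0$. Call the zeros for $n=1,2$ *resonant*. Those for $n=1$, denoted $q_-<q_+$, exist only above $v_c$. Avoiding (4) guarantees the following:

- Resonant points are simple, hence different from $\sigma$, where the group velocity equals $v$.
- Resonant points and $\sigma$ differ from the Bragg points $\pm k/2$.
- $|q_\pm|\ne k$.

Choose a compactly supported cutoff $\Pi=\Pi_\theta(\xi)$, smooth in both variables. It equals 1 near the resonant points and 0 near $\sigma$ and $\pm k/2$. Then $\mathcal D^{-1}(1-\Pi)$ maps profiles to profiles. Put $Y_1=\mathcal D^{-1}(1-\Pi)G$.

At $w=0$, (10) gives $h=v(f-g_y)$ and $(\gamma^2-\partial_y^2)g=(\gamma c-\partial_y)f$, with $f=-2\epsilon sc\cos(ky+\zeta)$. Hence

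$$\epsilon\hat G=\frac1\Omega\int f\,(c-i\Xi)\,e^{-i\xi y}dy,\qquad \Omega=\gamma\omega-\sigma\xi,\quad \Xi=\gamma\xi-\sigma\omega .$$

At $\xi=q_\pm$ we have

$$\Omega=k\sigma,\qquad \Xi=\pm\beta,\qquad q_\pm+k=\gamma b_\pm,\qquad \omega'(q_\pm)-v=\pm\frac{\beta}{\gamma\sigma b_\pm}.$$

Use $\gamma sc=s_y$, $2sc^2=s+\gamma^{-2}s_{yy}$ and $1-b_\pm^2\pm2\beta b_\pm=-k^2$. The coefficient $G^{(1)}$ of $e^{-i\zeta}$ then satisfies

$$\hat G^{(1)}(q_\pm)=\frac{\pi k}{2\gamma\sigma}\operatorname{sech}\frac{\pi b_\pm}2 .$$

Define

$$\alpha_\pm=\frac{M_\pm\hat G^{(1)}}{\omega\,|\omega'-v|}\bigg|_{\xi=q_\pm},\qquad w_\pm=M_\pm^{-1}\big[\omega+iv(k\partial_\zeta-\partial_y)\big]\chi_\pm\operatorname{Re}\big(\alpha_\pm e^{iq_\pm y-i\zeta}\big).$$

Below $v_c$ we set $w_\pm=0$ and omit the outgoing waves throughout.

Up to a profile, $w_\pm$ equals $\hat G^{(1)}(q_\pm)|\omega'(q_\pm)-v|^{-1}\chi_\pm e^{iq_\pm y-i\zeta}$. The profile $e^{i\zeta}\mathcal D(\chi_\pm e^{iq_\pm y-i\zeta})$ has Fourier transform $|\omega'(q_\pm)-v|$ at $q_\pm$ and 0 at $q_\mp$. So $G-\mathcal D(w_++w_-)$ can be divided by the symbol of $\mathcal D$. This gives a profile $Y_0$ with

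$$w_1=w_++w_-+Y_0,\qquad \mathcal Dw_1=G.$$

The function $w_1$ is the outgoing solution $(\mathcal D+0)^{-1}G$. By the Plemelj formula,

$$\frac1{2\pi}\int_0^{2\pi}\langle w_1,G\rangle\,d\zeta=\sum_\pm\frac{|\hat G^{(1)}(q_\pm)|^2}{2|\omega'(q_\pm)-v|}=\mathcal P. \tag{12}$$

### D. The mean trajectory

By Lemma 1, every profile satisfies

$$\frac d{dt}\langle w,H\rangle=\langle w,\mathcal DH\rangle+\epsilon\langle G,H\rangle+O(\epsilon^2+|w|_-^2). \tag{13}$$

We use this to remove the fast oscillations of $X$ and $\theta$. Set

$$8\cosh\tilde\theta=\mathcal E+\epsilon\langle w,Y_1\rangle-\epsilon^2f_2,\qquad \tilde X=X-\langle w,\mathcal D^{-1}H_X\rangle-\epsilon f_3,$$

where $f_2,f_3$ are the periodic functions of mean zero with

$$kv\,\partial_\zeta f_2=\mathcal P+\langle G,Y_1\rangle-\langle w_1,\Pi G\rangle,\qquad kv\,\partial_\zeta f_3=-\langle G,\mathcal D^{-1}H_X\rangle-\frac{V_0}{8\sigma\gamma^2}.$$

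The second right-hand side is a first harmonic. The first equals $\mathcal P-\langle w_1,G\rangle+kv\partial_\zeta\langle w_1,Y_1\rangle$, which has mean zero by (12). Equations (7), (9) and (13) now give

$$\tilde\theta=\theta+\frac{\epsilon V_0}{8\sigma}+O(\epsilon^2+\epsilon|w|_-),\qquad \dot{\tilde X}=\tanh\tilde\theta+e_1,\qquad \dot{\tilde\theta}=-\epsilon^2\Gamma(\tilde\theta)+e_2, \tag{14}$$

$$|e_1|\le C(\epsilon^2+|w|_-^2),\qquad |e_2|\le C\epsilon\big(|\Pi(w-\epsilon w_1)|_-+\epsilon^2+|w|_-^2\big). \tag{15}$$

We start from $X(0)=0$ and $\theta(0)=\theta_0$. On $[-2L,T]$ let

$$\dot\theta_*=-\epsilon^2\Gamma(\theta_*),\qquad 8\cosh\theta_*(0)=8\cosh\theta_0+\epsilon V_0(0,\theta_0),\qquad X_*=\int_0^t\tanh\theta_*\,dt'.$$

Then $\theta_*=\vartheta(\epsilon^2t)+O(\epsilon)$.

The curve $X_*$ is not accurate enough to fix the phase of the radiation. We correct it with $\psi=\tilde X-\tilde X(0)-X_*$, extended by zero to $t<0$. Choose $j\in C_c^\infty(0,1)$ with $\int j=1$ and $\int tj\,dt=0$. With $\ell=\epsilon^{-0.95}$ and $j_\ell=\ell^{-1}j(\cdot/\ell)$, define

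$$\bar X=X_*+j_\ell*\psi,\qquad \tanh\bar\theta=\dot{\bar X},\qquad e=\dot{\bar\theta}+\epsilon^2\Gamma(\bar\theta).$$

These depend only on the past of the solution. Write $\bar y=x-\bar X$ and $d=|X-\bar X|+|\theta-\bar\theta|$. For a profile, $\bar H$ means $H(\bar y,k\bar X,\bar\theta)$.

We argue by continuity. Our first bootstrap assumption is

$$|X-\bar X|\le1,\quad |\tilde\theta-\bar\theta|\le\epsilon,\quad |e|\le\epsilon^{2.01},\quad |\partial_t^n\bar\theta|\le\epsilon^2\ \ (2\le n\le8). \tag{16}$$

It implies $\theta-\bar\theta=O(\epsilon)$ and $\bar\theta-\theta_*=o(1)$.

### E. The wave emitted along the mean trajectory

For each sign, a ray leaves the kink at time $t_e\in[-2L,t]$ with wavenumber $q=q_\pm(\bar\theta(t_e))$ and velocity $v_g=\omega'(q)$:

$$x=\bar X(t_e)+v_g\,(t-t_e).$$

Differentiating $\omega(q)=v(q+k)$ gives $(v_g-v)\,dq=(q+k)\,dv$. Hence $\kappa=\Gamma\,\partial_\theta v_g/(v_g-v)$ is positive. With $\tau=\epsilon^2(t-t_e)$, and coefficients evaluated at $\bar\theta(t_e)$,

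$$\frac{\partial x}{\partial t_e}=-(v_g-v)\big[1+\kappa\tau+O(\epsilon^{-2}|e(t_e)|)\big]. \tag{17}$$

Thus the rays of a decelerating kink never cross, and $t_e$ is a smooth function of $(x,t)$ on each side. The phase

$$\Theta=-k\bar X(t_e)+q\,(x-\bar X(t_e))-\omega(q)(t-t_e)$$

is stationary in $t_e$, so $\Theta_x=q$ and $\Theta_t=-\omega(q)$.

Introduce the Bloch coefficients

$$\lambda_{\pm1}=-\frac1{2k(k\pm2q)},\qquad \lambda_{\pm2}=-\frac{\lambda_{\pm1}}{8k(k\pm q)} .$$

Along each ray solve

$$-2i\omega(q)\Big[a_\tau+\frac{\kappa a}{2(1+\kappa\tau)}\Big]+\frac{\lambda_1+\lambda_{-1}}2a=\frac{|a|^2a}8,\qquad a|_{\tau=0}=\alpha_\pm\,\chi(3+t_e/L). \tag{18}$$

The solution is global, because $|a|^2(1+\kappa\tau)$ is constant. Define

$$\eta_\pm=\epsilon\chi_\pm(\bar y)\operatorname{Re}\Big[ae^{i\Theta}\Big(1+\sum_{0<|n|\le2}\epsilon^{|n|}\lambda_ne^{inkx}\Big)\Big],$$

$$W_\pm=M_\pm^{-1}(\omega\eta_\pm+i\partial_t\eta_\pm),\qquad E_\pm=\chi_\pm(\bar y)M_\pm(q)^{-1}ae^{i\Theta},$$

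where $M_\pm$ is taken at the true rapidity $\theta(t)$. Our approximation to $w$ is

$$W=W_++W_-+\epsilon(Y_1+\bar Y_0-\bar Y_1)+\epsilon^2Y_2+W_3 .$$

The profile $Y_2$ is independent of the solution and is chosen in Lemma 3. The last term is

$$W_3=\frac{\epsilon^3}{48}\sum_\pm\left[\frac{E_\pm^3}{\omega(3q)-3\omega(q)}+\frac{E_\pm^{*3}}{\omega(3q)+3\omega(q)}+\frac{3|E_\pm|^2E_\pm^*}{2\omega(q)}\Big(1-\frac1{M_\pm(q)M_\pm(-q)}\Big)\right].$$

By (16) and (17), the amplitudes are bounded and supported on a length $O(\epsilon^{-2})$. Their derivatives are $O(1)$ in $L^2$, and the derivatives of $q$ are $O(\epsilon^2)$ uniformly. For any such amplitude $\mathsf a$, fixed integer $n$, and smooth multiplier $b$ of order at most one,

$$\|b(\mathsf ae^{in\Theta})-b(nq)\,\mathsf ae^{in\Theta}\|\le C. \tag{19}$$

To see this, write $b=b\omega^{-4}(1-\partial_x^2)^2$ and apply the differential operator directly. The kernel of $b\omega^{-4}$ is bounded and rapidly decreasing. Taylor's formula under the convolution bounds its error by $C(\|\mathsf a_x\|+\|q_x\|_\infty\|\mathsf a\|)$.

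Write $E=E_++E_-$. From (19),

$$\|W-\epsilon\omega(q)E\|+\|\omega^{-1}W-\epsilon E\|+\|\omega^{-1}W\|_\infty\le C\epsilon. \tag{20}$$

Moreover, $ae^{i\Theta}=\alpha_\pm e^{iq_\pm\bar y-ik\bar X}+O(\epsilon^2\langle\bar y\rangle^3)$, with coefficients at $\bar\theta(t)$, and likewise for derivatives. Therefore

$$|W-\epsilon w_1|_-\le C\epsilon(\epsilon+d). \tag{21}$$

**The tail.** In case (c) we take $w(0)=\epsilon\omega(q)E|_{t=0}$. This is explicit, since $\bar X=X_*$ for $t\le0$. It is $O(\epsilon)$ pointwise and $O(\epsilon L^{1/2})$ in $L^2$, which gives the sizes stated in the theorem. In case (b), $\epsilon L^{1/2}=\delta$, so $w(0)=0$ is within $C\delta$ of the tail. In case (a), $E=0$.

In every case $R=w-W$ satisfies $\|R(0)\|\le C\delta$. Let $r=|R|_-$, write $\|\cdot\|_2$ for the norm of $L^2(0,t)$, and set

$$\rho(t)=\delta+\sup_{[0,t]}\|R\|+\big\||\Pi R|_-\big\|_2+\epsilon^{1/2}\|r\|_2 .$$

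Our second bootstrap assumption is

$$\rho\le\epsilon^{-0.01}\delta. \tag{22}$$

It implies $\rho\le\epsilon^{0.59}$, $\sup m\le C\rho$, $\|w\|\le C$ and $\|m^3\|\le C(\epsilon^2+\rho^3)$. In particular, Lemma 1 continues to apply.

### F. Feedback and residual

**Lemma 2.** *Under (16) and (22),*

$$|\theta-\theta_*|\le C\rho,\qquad \|e\|_2+\|\ddot{\bar\theta}\|_2\le C\epsilon\rho,\qquad \epsilon\|d\|_2+\|\tilde\theta-\bar\theta\|_2\le C\delta+o(1)\rho,$$

*and the inequalities (16) are strict.*

*Proof.* Put $\rho'=\rho+\epsilon\|d\|_2$. Equations (15) and (21) give

$$\|e_1\|_2\le C(\epsilon+\epsilon^{-1/2}\rho^2)\le C\ell\epsilon\rho,\qquad \|e_2\|_2\le C\epsilon\rho'.$$

The function $\nu=\tanh\tilde\theta-\tanh\theta_*$ has $\nu(0)=O(\epsilon\delta)$. Gronwall's inequality in (14) yields $|\nu|\le C\rho'$ and $\|\dot\nu\|_2\le C\epsilon\rho'$.

We have $\dot\psi=\nu+e_1$. Moving $\nu(0)e^{-t}$ from $\nu$ into $e_1$, we may assume $\nu(0)=0$. The moment conditions on $j$ and Young's inequality then give

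$$\|j_\ell*\psi-\psi\|_2\le C(\ell\|e_1\|_2+\ell^2\|\dot\nu\|_2)\le C\ell^2\epsilon\rho',$$

$$\|j_\ell*\dot\psi-\nu\|_2\le C\ell\epsilon\rho',\qquad \|\partial_t^n(j_\ell*\psi)\|_2\le C\epsilon\rho'\quad(n\ge2).$$

By Cauchy–Schwarz, the same bounds hold pointwise with an extra factor $\ell^{-1/2}$.

Since $|X-\tilde X|\le C(\epsilon+r)$ and $|\tilde X(0)|\le C\delta$, we obtain $\epsilon\|d\|_2\le C\delta+C\epsilon^{0.1}\rho'$. Hence $\rho'\le C\rho$, and the stated estimates follow. The pointwise bounds are

$$|X-\bar X|\le C\epsilon^{0.165},\qquad |\tilde\theta-\bar\theta|\le C\epsilon^{1.115},\qquad |e|+|\partial_t^n\bar\theta|\le C\epsilon^{2.065}\quad(2\le n\le 8).$$

These improve (16). ∎

**Lemma 3.** *For a suitable $Y_2$,*

$$R_t+i\omega R=\mathcal LR+F_1+F_2+F_3, \tag{23}$$

*where $\hat F_2$ is supported in $\operatorname{supp}\Pi_\theta\cup\operatorname{supp}\Pi_{\bar\theta}$, and*

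$$\|F_1\|\le C\Big[\frac\delta T+(\epsilon^2+\|\omega^{-1}R\|_\infty^2)\rho+\epsilon r^2+\epsilon^2d+\epsilon|\tilde\theta-\bar\theta|\Big],$$

$$|F_2|_+\le C(\epsilon^2+\epsilon d),\qquad |F_3|_+\le C\epsilon r.$$

*Proof.* **Far field.** With $\Box=\partial_t^2-\partial_x^2$,

$$(\Box+1)(ae^{i\Theta})=e^{i\Theta}\Big[-2i\omega(q)\big(a_t+v_ga_x+\tfrac12a\,\partial_xv_g\big)+\Box a\Big].$$

By (17), $\partial_xv_g=\epsilon^2\kappa/(1+\kappa\tau)+O(|e(t_e)|)$. Second derivatives of $t_e$ are $O(\epsilon^2+\epsilon^{-2}|\ddot{\bar\theta}(t_e)|)$.

For $t_e\ge-L$, first derivatives of $a$ and $q$ are therefore $O(\epsilon^2)$, and second derivatives are $O(\epsilon^4+|\ddot{\bar\theta}(t_e)|)$. The rest of the support has length $O(L)$, and there the bounds are $O(L^{-1})$ and $O(L^{-2})$.

The $\lambda_n$ cancel the terms $e^{i\Theta+inkx}$, $n\neq0$, through relative order $\epsilon^2$. Equation (18) handles $n=0$. Changing variables from $x$ to $t_e$, and using Lemma 2 and (5), we get

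$$(\Box+1+\epsilon\cos kx)\eta_\pm=\frac{\epsilon^3}8\chi_\pm(\bar y)|a|^2\operatorname{Re}(ae^{i\Theta})+\epsilon\bar S_\pm+\epsilon^2\bar S'_\pm+O_{L^2}\Big(\epsilon^2\rho+\frac\delta T\Big). \tag{24}$$

The profiles $S_\pm,S'_\pm$ come from differentiating $\chi_\pm$, and $iM_\pm^{-1}S_\pm=\mathcal Dw_\pm$. We insert (24) in the exact identity

$$(\partial_t+i\omega-\mathcal L_\pm)W_\pm=iM_\pm^{-1}(\Box+1+\epsilon\cos kx)\eta_\pm .$$

**Cubic terms.** By (20),

$$\big\|u-\sin u-\tfrac16\epsilon^3(\operatorname{Re}E)^3\big\|\le C\epsilon^3+C(\epsilon^2+\|\omega^{-1}R\|_\infty^2)\|R\| .$$

By (19), the cubic term in (24) supplies the harmonic $e^{i\Theta}$ of $\frac i6\epsilon^3(\operatorname{Re}E)^3$. The expression $(\partial_t+i\omega)W_3$ supplies what is missing in $e^{-i\Theta}$ and $e^{\pm3i\Theta}$. The errors, and $\mathcal LW_3$, are $O(\epsilon^3)$ in $L^2$. They go into $F_1$, together with $\epsilon N$.

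**Localized terms of order $\epsilon$.** The ansatz produces $\epsilon(1-\Pi)G$ on the true trajectory. On the mean trajectory it produces $\epsilon\mathcal D(w_1-Y_1)=\epsilon\Pi G$. The defect $\epsilon(\Pi G-\overline{\Pi G})$ goes into $F_2$.

**Remaining localized terms.** Apart from $O(\epsilon^3)$ errors and those involving $Y_2$, these are, up to sign:

1. $\epsilon\mathcal Kw$ and $i\epsilon^2M_\pm^{-1}\bar S'_\pm$;
2. $i\epsilon\,[M_\pm^{-1}(\theta)-M_\pm^{-1}(\bar\theta)]\bar S_\pm$;
3. $\epsilon\,[(\dot X-v)(k\partial_\zeta-\partial_y)+\dot\theta\,\partial_\theta]Y_1$;
4. $\epsilon\mathcal L(Y_1+\bar Y_0-\bar Y_1)$ and $(\mathcal L-\mathcal L_\pm)W_\pm$.

The last is localized because $\eta_\pm$ is supported on one side of the kink.

Substitute (7), (21) and its analogue for each $W_\pm$. In item 2 use the first relation in (14), which gives

$$\theta-\bar\theta=-\frac{\epsilon V_0}{8\sigma}+O(\epsilon^2+\epsilon r+|\tilde\theta-\bar\theta|).$$

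Then replace the mean trajectory by the true one, at a cost $O(\epsilon^2d)$. The total contribution to (23) is $\epsilon^2H$ for a fixed profile $H$, plus terms allowed in $F_1$ and $F_3$.

Choose $Y_2=\mathcal D^{-1}(1-\Pi)H$. This leaves $\epsilon^2\Pi H$, which goes into $F_2$, and an error $O(\epsilon^3+\epsilon^2r)$, which goes into $F_1$. ∎

### G. Control of the remainder

Consider $I=[t_0,t]$ of length at most $\mu\epsilon^{-2}$, where $\mu$ is small and will be fixed at the end. Write $\rho=\rho(t)$ and $\Lambda=\mu^{1/4}\epsilon^{-1/2}$. Time norms now refer to $I$, and constants are independent of $\mu$.

On $I$, both $\theta$ and $\dot X$ vary by $O(\mu)+o(1)$. We can therefore fix two smooth cutoffs with disjoint compact supports, both vanishing in a fixed neighborhood of $\sigma(t_0)$. The cutoff $P_0$ equals 1 on the supports of all $\Pi_\theta,\Pi_{\bar\theta}$ that occur. The cutoff $P_B$ equals 1 near $\pm k/2$.

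**Free estimates.** Consider $e^{-i(t'-t'')\omega}$ as a map from $|\cdot|_+$ at time $t''$ to $|\cdot|_-$ at time $t'$. By stationary phase its norm is at most $C\langle t'-t''\rangle^{-1/2}$. With a cutoff vanishing near $\sigma(t_0)$, the phase is nonstationary and the bound is $C\langle t'-t''\rangle^{-2}$.

We also use two standard facts [12]. One is the Strichartz estimate $\|\omega^{-1}e^{-it\omega}f\|_{L^4_tL^\infty_x}\le C\|f\|$. The other is the Christ–Kiselev lemma: an integral operator bounded from $L^2_t$ to $L^4_t$ remains bounded when restricted to past times.

Suppose $z_t+i\omega z=F_1+F_2+F_3$ with $F_2=P_0F_2$. The $TT^*$ argument and Young's inequality give, on $I$ or any subinterval,

$$\big\||P_0z|_-\big\|_2+\big\||P_Bz|_-\big\|_2+\Lambda^{-1}\big\||z|_-\big\|_2+\|\omega^{-1}z\|_{L^4L^\infty}\le C(\|z_{\rm initial}\|+\mathcal N), \tag{25}$$

$$\mathcal N=\|F_1\|_{L^1L^2}+\big\||F_2|_+\big\|_2+\Lambda\big\||F_3|_+\big\|_2 .$$

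**Step 1: short windows.** Divide $I$ into at most $2\epsilon\min(T,\mu\epsilon^{-2})$ windows of length at most $1/\epsilon$. On each window, treat $\mathcal LR$ as part of $F_1$ and use $\|\omega^{-1}R\|_\infty^2\le C\rho^2\le C\epsilon$. By Lemmas 2 and 3, the right side of (25) is at most $C\rho$. Summing over windows and using (5) and (22),

$$\int_I\|\omega^{-1}R\|_\infty^2\,dt'\le C\epsilon^{1/2}T\rho^2=o(1),\qquad \epsilon^{1/2}\big\||P_BR|_-\big\|_2\le C\mu^{1/2}\rho . \tag{26}$$

The forces in (23) therefore satisfy, on all of $I$,

$$\mathcal N\le C\delta+(C\mu^{1/4}+o(1))\rho. \tag{27}$$

**Step 2: away from the Bragg points.** The operator $\mathcal L$ is the sum of $-\dot\theta\mathcal J$, with $\mathcal J=\sum\chi_\pm M_\pm^{-1}\partial_\theta M_\pm$, and of lattice terms. Each lattice term has the form $\epsilon\chi_\pm e^{inkx}bR$ or $\epsilon\chi_\pm e^{inkx}bR^*$, with $|n|=1$ and $b$ a smooth multiplier.

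Define $\epsilon\mathcal TR$ as the sum of the lattice terms with $b$ replaced, respectively, by

$$\frac{ib(\xi)[1-P_B(\xi+nk)]}{\omega(\xi+nk)-\omega(\xi)}\qquad\text{or}\qquad \frac{ib(\xi)[1-P_B(\xi+nk)]}{\omega(\xi+nk)+\omega(\xi)} .$$

These are smooth bounded symbols. Indeed, the first denominator vanishes only at $\xi+nk=nk/2$, and its modulus tends to $k$ at infinity. Put

$$z=(1-P_B)\big[R+(\theta-\bar\theta)\mathcal JR\big]+\epsilon\mathcal TR .$$

Then $z-(1-P_B)R$ is $O(\epsilon\|R\|)$ in $L^2$ and $O(\epsilon r)$ in $|\cdot|_-$. The term $\mathcal LR$ cancels to first order. Since $\dot{\bar\theta}=O(\epsilon^2)$ and commutators with $\chi_\pm$ are local,

$$z_t+i\omega z=(1-P_B)F+O_{L^2}(\epsilon\|F\|+\epsilon^2\rho)+O_{|\cdot|_+}(\epsilon r),$$

where $F=F_1+F_2+F_3$. Applying (25) and (27), and adding the Bragg part from (26), we obtain

$$\big\||P_0R|_-\big\|_2\le C\rho(t_0)+(C\mu^{1/4}+o(1))\rho,\qquad \epsilon^{1/2}\|r\|_2\le C\mu^{1/4}\rho . \tag{28}$$

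**Step 3: energy.** Let

$$\mathcal U(R)=\frac12\sum_\pm\int\chi_\pm\cos kx\,\big(\omega^{-1}\operatorname{Re}M_\pm R\big)^2dx,\qquad \mathcal Q=\tfrac12\|R\|^2+\epsilon\,\mathcal U .$$

Because $M_\pm$ is unitary, the lattice part of $\mathcal LR$ equals $-i\epsilon\omega\nabla\mathcal U$, up to $\epsilon$ times a local operator. Likewise, $\mathcal J$ is skew-adjoint up to a local operator.

The field $-i\omega\nabla\mathcal Q$ conserves $\mathcal Q$. The explicit time derivative of $\mathcal U$ is $O(r^2+\epsilon\|R\|^2)$. Hence

$$\dot{\mathcal Q}=\langle R+\epsilon\nabla\mathcal U,F\rangle+O(\epsilon r^2+\epsilon^2\|R\|^2).$$

Use $\langle R,F_2\rangle=\langle P_0R,F_2\rangle$, $|\langle R,F_3\rangle|\le C\epsilon r^2$ and (28). This gives

$$\sup_I\|R\|^2\le C\rho(t_0)^2+C\rho\,\mathcal N+C\mu^{1/2}\rho^2. \tag{29}$$

**Proof of the theorem.** Since $\Pi=\Pi P_0$, estimates (27)–(29) imply

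$$\rho(t)\le C\rho(t_0)+C\sqrt{\delta\rho(t)}+(C\mu^{1/8}+o(1))\rho(t).$$

Fix $\mu$ small and then take $\epsilon$ small. As $\delta\le\rho(t_0)$, we get $\rho(t)\le C\rho(t_0)$.

The number of intervals needed to cover $[0,T]$ is bounded independently of $\epsilon$, so $\rho\le C\delta$. This improves (22), and Lemma 2 improves (16). Both hold strictly at $t=0$, and hence hold up to $T$. Finally,

$$|\theta-\vartheta(\epsilon^2t)|+|\dot X-\tanh\theta|+\sup_x|\phi-K|\le C\rho$$

by Lemmas 1 and 2. ∎

The proof uses the initial radiation only through $\|R(0)\|\le C\delta$. The theorem therefore survives any $O(\delta)$ change of $w(0)$ in $L^2$.

## III. DISCUSSION AND CONCLUSIONS

The theorem gives length scale competition a precise form at weak modulation. Let $l=1/\gamma$ be the kink width. For $kl<(1-v^2)/v$, the rate (2) vanishes. In the opposite limit,

$$\mathcal P\sim\frac{\pi^2k^2l^2}{2\sigma^2(1+v)}\exp\Big(-\frac{\pi kl}{1+v}\Big),\qquad k\to\infty .$$

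Long wavelengths shake the kink too slowly to excite phonons, and short ones average out over its width. Appreciable deceleration is confined to the range between them.

For $k=3$ and $v_0=1/2$, part (c) follows the kink down to any velocity above $\sqrt{13}/9\approx0.40$. For $k\le1/\sqrt6$ there is no exceptional velocity in $(v_c,1)$. The kink is then followed from any $v_0>v_c$ to within any prescribed distance of $v_c$. The threshold of [5,6] is thus a true feature of (1) as $\epsilon\to0$, despite the velocity oscillations pointed out in [2].

The reduction of [3] behaves differently in this limit. With $\alpha=\pi^2/12$, and $P,Q$ the momenta conjugate to the position and width, its Hamiltonian is

$$\frac l{16}\Big(P^2+\frac{Q^2}\alpha\Big)+4\Big(l+\frac1l\Big)+\frac{2\pi\epsilon kl^2}{\sinh(\pi kl/2)}\cos kX .$$

**Proposition.** *Fix $k>0$ and $v_0\in(0,1)$. If the initial data of this system tend to those of the kink with velocity $v_0$ as $\epsilon\to0$, then $\sup_{t}|\dot X(t)-v_0|\to0$.*

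*Proof.* At $\epsilon=0$ the system is integrable [13], and the variable $\sqrt l$ is a radial harmonic oscillator. In terms of its action $J$, the energy is

$$\sqrt{P^2+64}\,\Big(1+\frac J{8\sqrt\alpha}\Big),$$

and the kink has $J=0$. On an energy level, the frequency ratio is proportional to $(P^2+64)^{3/2}/P$. This is analytic and nonconstant, so there are annuli arbitrarily close to $J=0$ on which the return map has nonzero twist.

By Moser's theorem [14], a small smooth exact area-preserving perturbation of such a map has an invariant circle. For small $\epsilon$, the corresponding torus separates the three-dimensional energy level and keeps $J$ small forever. Energy conservation then keeps $P$, $l$ and $\dot X=lP/8$ near their initial values. ∎

The reduced model therefore predicts no loss where part (c) proves a loss of order one. The width can store energy temporarily, but only the outgoing waves can carry it away.

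Our result has definite limits. It does not describe pinning at $\epsilon=0.7$ and does not contradict the simulations in [2,3]. For a kink without a tail above threshold, we reach times $\epsilon^{-8/5}$ rather than $\epsilon^{-2}$, because the sharp front of the emitted wave is left in the remainder. Passage through the velocities (4) remains open. So does the $\phi^4$ model, where no Bäcklund transformation is available.
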